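\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}

\title[Full RSB in the Hopfield model]{Full replica symmetry breaking in the Hopfield model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Parisi measure of the Hopfield model has connected support at every load $\alpha>0$ and every inverse temperature $\beta>0$, whether or not a pattern is retrieved. The measure is either a point mass, or it has a smooth density on an interval and atoms only at the endpoints. The second alternative holds throughout the spin glass phase, which begins at $\beta=1/(1+\sqrt\alpha)$, and also in the retrieval phase at low temperature. Gaps are excluded by a concavity property of $(\Gamma')^{-1/2}$, where $\Gamma$ is the self-consistency function. This property strengthens Lopatto's crossing inequality for the Sherrington--Kirkpatrick model.
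\end{abstract}

\maketitle

\section{Introduction}

The Hopfield model \cite{Hopfield} with $n$ neurons and $M_n$ patterns has the Hamiltonian
\[
 H_n(\sigma)=\frac1{2n}\sum_{k=1}^{M_n}\Bigl(\sum_{i=1}^n\xi_i^k\sigma_i\Bigr)^2,
 \qquad \sigma\in\{-1,1\}^n,
\]
where the $\xi_i^k$ are independent uniform signs and $M_n/n\to\alpha\in(0,\infty)$. Ali, Boursier, Chen, Ho, Issa, and Mourrat \cite{ABCHIM} recently computed the free energy
\[
 F(\alpha,\beta)=\lim_{n\to\infty}\frac1n\E\log\Bigl(2^{-n}\sum_\sigma\e^{\beta H_n(\sigma)}\Bigr)
\]
for all $\alpha,\beta>0$. To state their formula, let $\mathcal M_L$ be the set of probability measures with compact support in $[0,L)$. For $\nu\in\mathcal M_L$, put $\zeta(t)=\nu([0,t])$ and $\Delta(t)=\int_t^L\zeta(s)\dd s$, and let $u$ solve
\begin{equation}\label{eq:pde}
 u_t+\tfrac12\bigl(u_{xx}+\zeta(t)u_x^2\bigr)=0,\qquad u(L,x)=\log\cosh x.
\end{equation}
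Define
\[
 \mathcal P(L,h,\nu)=u(0,h)+\frac\alpha2\int_0^L\Bigl(\frac1{\Delta(t)}-\frac1{L-t}\Bigr)\dd t
 +\frac\alpha2\Bigl(1+\log\frac L{\alpha\beta}\Bigr)-\frac{L+h^2}{2\beta}.
\]
With the substitutions $L=\alpha\beta r^2$ and $t=Ls$, \cite[Theorem~1.1]{ABCHIM} reads
\begin{equation}\label{eq:formula}
 F(\alpha,\beta)=\sup_{L>0,\ 0\le h\le\beta}\ \inf_{\nu\in\mathcal M_L}\mathcal P(L,h,\nu).
\end{equation}
By \cite[Proposition~1.2]{ABCHIM}, the supremum is attained and does not change if $h$ ranges over $\R$. For each $(L,h)$, the infimum is attained at a unique measure $\nu_{L,h}$, which is supported in $[0,L^2/(\alpha+L)]$. We call it the Parisi measure. The parameter $h/\beta$ plays the role of the overlap with a stored pattern, so maximizers with $h>0$ describe retrieval. For Gaussian patterns, \eqref{eq:formula} holds with $h$ fixed at zero \cite[Theorem~1.3]{ABCHIM}.

Our subject is the form of $\nu_{L,h}$. Amit, Gutfreund, and Sompolinsky \cite{AGS} found that the replica-symmetric solution is unstable in the whole spin glass phase, below the temperature $1+\sqrt\alpha$, and in the coldest part of the retrieval phase. One-step and two-step corrections were computed in \cite{CAG,SK}, and a continuous Parisi solution was proposed by Tokita \cite{Tokita}; see \cite{Numerics} for recent numerical work. Talagrand \cite{Tal98} proved replica symmetry for $\beta(1+\sqrt\alpha)<1$. For Gaussian patterns, Camilli, Contucci, and Mingione \cite{CCM} announced that the order parameter is not a point mass when $\beta(1+\sqrt\alpha)>1$. To our knowledge, the type of symmetry breaking has not been determined rigorously for any $(\alpha,\beta)$.

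For the Sherrington--Kirkpatrick (SK) model, the corresponding question has been settled. Zhou \cite{Zhou} proved that the support is an interval near the critical temperature. Lopatto proved this at all temperatures, first at zero field \cite{L1} and then at positive field \cite{L2}. We build on the method of \cite{L1} to prove the following.

\begin{theorem}\label{thm:main}
Let $\alpha,L>0$ and $h\ge0$. Then $\supp\nu_{L,h}$ is an interval $[t_-,t_+]$, and $t_-=0$ if and only if $h=0$. If $t_-<t_+$, then
\begin{equation}\label{eq:form}
 \nu_{L,h}(\mathrm dt)=c_-\delta_{t_-}(\mathrm dt)+\varrho(t)\mathbf 1_{(t_-,t_+)}(t)\dd t+c_+\delta_{t_+}(\mathrm dt),
\end{equation}
where $\varrho\in C^\infty([t_-,t_+])$ is strictly positive on $(t_-,t_+)$ and $c_+\ge3/11$. In this case $c_->0$ if $h>0$, and $c_-=0$ if $h=0$.
\end{theorem}

Thus symmetry is never broken in finitely many steps. We speak of \emph{full replica symmetry breaking} when $t_-<t_+$. The next theorem shows that this occurs in equilibrium.

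\begin{theorem}\label{thm:phases}
Let $(L,h)$ be any maximizer in \eqref{eq:formula}. If $\beta(1+\sqrt\alpha)\le1$, then $\nu_{L,h}$ is a point mass. If $\beta(1+\sqrt\alpha)>1$, then there is full replica symmetry breaking in each of the cases
\[
 \textup{(a) } h=0,\qquad \textup{(b) } \alpha\ge\tfrac14,\qquad
 \textup{(c) } \beta\ge3\alpha^{-1/2}\e^{1/(2\alpha)}.
\]
For Gaussian patterns and any maximizing $L$, there is full replica symmetry breaking if and only if $\beta(1+\sqrt\alpha)>1$.
\end{theorem}

Case (a) is the entire spin glass phase. For $\alpha<(\pi-2)^2/(8\pi)$ and large $\beta$, every maximizer has $h>0$ by \cite[Proposition~1.6]{ABCHIM}. Case (c) then gives full replica symmetry breaking with two atoms in the retrieval phase. As $\alpha\to0$, the predicted threshold there is the one in (c) with $3$ replaced by $3\sqrt{2\pi}/4\approx1.88$ \cite{AGS,ABCHIM}. As in \cite{L1,L2}, our theorems concern the minimizer of the variational problem. We do not address convergence of the overlap under the Gibbs measure.

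\subsection{Outline of the proof}

Let $X$ be the optimal diffusion started at $h$, let $\Gamma(t)=\E u_x(t,X_t)^2$, and let $S=\Gamma'$.

\medskip\noindent\emph{Step 1: Reduction to a concavity property.}
At points of the support, optimality gives $\Gamma(t)=\alpha\int_0^t\Delta^{-2}$ and $S^{-1/2}\ge\Delta/\sqrt\alpha$. In the SK model, $S$ is compared with a constant, and gaps are excluded by the implication $S'=0\Rightarrow S''>0$. Here $S^{-1/2}$ is compared with $\Delta/\sqrt\alpha$, which is affine and strictly decreasing on a gap. We therefore need information where $S'>0$, and we prove that on a gap
\begin{equation}\label{eq:intro}
 \Gamma\le tS\ \text{ and }\ S'\ge0\quad\Longrightarrow\quad SS''>\tfrac32(S')^2.
\end{equation}
The conclusion says that $(S^{-1/2})''<0$, or that $\Gamma$ has positive Schwarzian derivative. The hypotheses hold at some point of any gap and then persist. This forces $S^{-1/2}<\Delta/\sqrt\alpha$ at the right endpoint, which is impossible.

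\medskip\noindent\emph{Step 2: The covariance identity.}
Lopatto \cite{L1} writes $S'/(2S)$ as the mean $f$ of an increasing function $\Phi$, and expresses the derivative of $f$ through two covariances and a multiple of $f$. We observe that this multiple absorbs the extra square in \eqref{eq:intro} when $f\ge0$ (Lemma~\ref{lem:identity}). For $h=0$, the monotonicity results of \cite{L1} would now finish the proof of \eqref{eq:intro}.

\medskip\noindent\emph{Step 3: The retrieval field.}
For $h>0$, the functions in the covariances need not be monotone. We use two facts instead. The symmetrized forward density is a sum of two log-concave functions with nearby logarithmic derivatives, which bounds its failure to be log-concave. Moreover, $\Gamma\le tS$ makes this failure small. We then control the covariances by counting sign changes.

\medskip\noindent\emph{Step 4: Marginal stability.}
On an interval of support, $S=\alpha/\Delta^2$. Differentiating once gives a formula for $\zeta$. Differentiating again expresses $\zeta'$ as a positive multiple of the combination of moments controlled by \eqref{eq:intro}.

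\medskip
The crossing strategy, the covariance identity, and the basic backward inequalities come from \cite{L1}. From \cite{L2} we take the hypothesis $\Gamma\le tS$, its use through a Gaussian comparison, and the normalization of the spatial variable. The profile bounds \eqref{eq:profile-b}, the inequality $xz'\le z$, and Proposition~\ref{prop:forward}(ii) also appear there; we include short proofs. The case $S'=0$ of \eqref{eq:intro} is \cite[Proposition~5.1]{L1} for $h=0$ and \cite[Theorem~2.3]{L2} for $h>0$. The latter is proved by moment inequalities and an extensive algebraic verification, which we do not use. Concavity of an inverse square root is a familiar criterion for full replica symmetry breaking in spherical models \cite{Tal06}, where the function in question is explicit.

\subsection{Organization}
Section~\ref{s:prelim} recalls the tools and derives the optimality conditions. Sections~\ref{s:backward} and~\ref{s:forward} establish shape inequalities for $u$ and for the law of $X_t$. Section~\ref{s:field} bounds the field, and Section~\ref{s:crossing} proves \eqref{eq:intro}. The theorems are deduced in Section~\ref{s:proof}.

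\section{Preliminaries}\label{s:prelim}

Primes denote $x$-derivatives for functions that depend on $x$, and $t$-derivatives for functions of $t$ alone. We write $g_t$ for the centered Gaussian density of variance $t$. The results of \cite{L1} are quoted with $\beta^2$ there replaced by $L$ and $\beta^2s$ by $t$.

\subsection{The Parisi equation and the optimal diffusion}

Fix $L>0$, $h\ge0$, and a probability measure $\nu$ on $[0,L]$. Put $B=u'$ and $C=u''$, and let
\[
 \mathrm dX_t=\zeta(t)B(t,X_t)\dd t+\mathrm dW_t,\qquad X_0=h,
\]
where $W$ is a standard Brownian motion. A \emph{moment} is the expectation of a polynomial in $B,C,C',\dots$, evaluated at $(t,X_t)$. With $m=\nu([0,t))$, we set
\begin{equation}\label{eq:moments}
\begin{gathered}
 \Gamma=\E B^2,\qquad S=\E C^2,\qquad S_1=\E\bigl[(C')^2-2mC^3\bigr],\\
 S_2=\E\bigl[(C'')^2-12mC(C')^2+6m^2C^4\bigr].
\end{gathered}
\end{equation}
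The following facts go back to \cite{AC}; see \cite[Proposition~2.1 and Lemma~2.2]{L1} and \cite[Lemma~2.1 and its proof]{L2}.

\begin{proposition}\label{prop:known}
\textup{(i)} The function $u$ is even in $x$, and $0\le u\le L+|x|$, $|B|\le1$, $0<C\le1$. Each spatial derivative of positive order is jointly continuous and is bounded uniformly in $\nu$. If $\zeta(t)=1$, then $u(t,x)=\log\cosh x+(L-t)/2$.

\textup{(ii)} If $\nu_k\to\nu$ weakly, then $u$ and its spatial derivatives converge uniformly, and $X_t$ converges in law. For a given $t$, one can choose finitely supported $\nu_k\to\nu$ that give the same masses as $\nu$ to $[0,t)$ and $\{t\}$.

\textup{(iii)} Every moment is Lipschitz in $t$, with derivative $e_0+\zeta e_1$ almost everywhere for two other moments $e_0,e_1$. In particular, $\Gamma'=S$ everywhere, and almost everywhere
\[
 S'=S_1,\qquad \frac{\mathrm d}{\mathrm dt}\E(C')^2-2m\frac{\mathrm d}{\mathrm dt}\E C^3=S_2.
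\]
On an open interval where $\zeta$ is constant, $S$ is smooth and $S''=S_2$.
\end{proposition}

\subsection{Optimality conditions}

For $\nu\in\mathcal M_L$ and $t<L$, let $q(t)=\alpha\int_0^t\Delta(s)^{-2}\dd s$. Since $\Delta$ is nonincreasing,
\begin{equation}\label{eq:q-convex}
 q(t)\le tq'(t).
\end{equation}

\begin{lemma}\label{lem:opt}
Let $\nu=\nu_{L,h}$. Every $t\in\supp\nu$ minimizes $\mathcal V(t)=\int_0^t(q-\Gamma)$ over $[0,L)$ and satisfies
\begin{equation}\label{eq:opt}
 \Gamma(t)=q(t),\qquad S(t)\le\alpha/\Delta(t)^2.
\end{equation}
If $0\in\supp\nu$, then $h=0$.
\end{lemma}

\begin{proof}
Let $\tilde\nu\in\mathcal M_L$ have distribution function $\tilde\zeta$. The derivative of $u(0,h)$ in the direction $\tilde\nu-\nu$ is $\frac12\int(\tilde\zeta-\zeta)\Gamma\dd t$; see the proof of \cite[Lemma~2.2]{L2}. By Fubini's theorem, the derivative of the integral term in $\mathcal P$ is $-\frac12\int(\tilde\zeta-\zeta)q\dd t$. Their sum, $\frac12\int\mathcal V\dd(\tilde\nu-\nu)$, is nonnegative. Choosing point masses for $\tilde\nu$ gives the first claim.

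Since $\mathcal V\in C^2$, \eqref{eq:opt} follows for $t>0$. If $0\in\supp\nu$, then $0\le\mathcal V'(0)=-B(0,h)^2$. Hence $h=0$, $\mathcal V'(0)=0$, and $\mathcal V''(0)\ge0$.
\end{proof}

\begin{lemma}\label{lem:stat}
Let $(L,h)$ be a maximizer in \eqref{eq:formula}, let $\nu=\nu_{L,h}$, and let $t_+=\max\supp\nu$. Then
\begin{equation}\label{eq:stat}
 \frac1\beta=1-\Gamma(t_+)+\frac\alpha{\Delta(t_+)},\qquad \frac h\beta=B(0,h).
\end{equation}
The first identity also holds if $h$ is fixed and only $L$ is optimized.
\end{lemma}

\begin{proof}
For $(\tilde L,\tilde h)$ near $(L,h)$, the minimizers $\tilde\nu=\nu_{\tilde L,\tilde h}$ are supported in a common interval $[0,\hat t\,]$ with $\hat t<L$. For a fixed measure on this interval, increasing $L$ by $\ell$ adds $\ell/2$ to $u$ and $\ell$ to $\Delta$ on $[0,\hat t\,]$. Therefore
\[
 2\partial_L\mathcal P=1-\frac1\beta-q(\hat t\,)+\frac\alpha{L-\hat t},\qquad
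 \partial_h\mathcal P=B(0,h)-\frac h\beta.
\]
These derivatives and $\mathcal P$ are jointly continuous in $L$, $h$, and the measure. By compactness and uniqueness, $\tilde\nu\to\nu$ as $(\tilde L,\tilde h)\to(L,h)$. Maximality gives
\[
 \mathcal P(\tilde L,\tilde h,\tilde\nu)\le\mathcal P(L,h,\nu)\le\mathcal P(L,h,\tilde\nu).
\]
Varying one parameter at a time, in both directions, shows that both derivatives vanish at $(L,h,\nu)$. Finally, $q-\alpha/\Delta$ is constant on $[t_+,L)$, and $q(t_+)=\Gamma(t_+)$.
\end{proof}

\subsection{Comparison principle}

\begin{lemma}\label{lem:comp}
Let $J=\R$ or $J=[0,\infty)$. Suppose that $v$ is continuous on $[t_1,t_2]\times J$, is $C^{1,2}$ in the interior, and satisfies there
\[
 |v|\le K(1+|x|),\qquad v_t\ge\tfrac12v''+bv'+cv,\qquad b\operatorname{sgn}x\le K,\qquad c\le K,
\]
for some constant $K$. If $v\ge0$ for $t=t_1$ and for $x\in\partial J$, then $v\ge0$.
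\end{lemma}

For bounded $v$, this is \cite[Lemma~2.7]{L1}. The proof there adds a small multiple of a barrier proportional to $1+x^2$, so it applies unchanged to linear growth.

\section{Backward inequalities}\label{s:backward}

In Sections~\ref{s:backward}--\ref{s:crossing}, $\nu$ is any probability measure on $[0,L]$, and $t\in(0,L)$ is a time with $m=\nu([0,t))>0$. At this time we define
\[
 z=-\frac{C'}{2C},\qquad P=z',\qquad a=mC,\qquad Q=P-a,\qquad H=z^2+a-2Q.
\]
The function $z$ is odd, the others are even, and
\begin{equation}\label{eq:rel}
 a'=-2za,\qquad (z^2+a)'=2zQ,\qquad H'=2(zQ-Q').
\end{equation}

\begin{proposition}\label{prop:backward}
The functions $z,Q,Q'$ are bounded. For $x\ge0$,
\begin{equation}\label{eq:backward}
 Q\ge0,\qquad -2zQ\le Q'\le zQ,\qquad xz'\le z.
\end{equation}
\end{proposition}

\begin{proof}
With $\zeta(t)$ in place of $m$, the boundedness and the inequalities $Q\ge0$ and $H'\ge0$ are contained in \cite[Proposition~3.1]{L1}. They imply $z\ge0$. Passing to $m\le\zeta(t)$ adds a nonnegative multiple of $C$ to $Q$. This preserves these statements because $C'=-2zC$.

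It remains to prove that
\[
 R=Q'+2zQ=(z'+z^2)'\qquad\text{and}\qquad E=z-xz'
\]
are nonnegative for $x\ge0$. Both depend only on $u$, so by Proposition~\ref{prop:known}(ii) we may assume that $\nu$ is finitely supported. We let the time run backward from $L$. On an interval where $\zeta=m$, put $\mathcal T=-\partial_t-\frac12\partial_x^2-mB\partial_x$. By \cite[Lemmas~3.3 and~3.4]{L1}, the functions $z,z',z''$ are bounded and $\mathcal Tz=-2Qz$. The rules
\[
 \mathcal T(g')=(\mathcal Tg)'+ag',\qquad \mathcal T(gk)=g\mathcal Tk+k\mathcal Tg-g'k'
\]
give $\mathcal TP=-2zQ'-2PQ+aP$ and $\mathcal T(P+z^2)=-2zR-3PQ$. Using $P'=R-2zP$, $Q'=R-2zQ$, and $E'=-xP'$, we obtain
\begin{align*}
 \mathcal TR&=-2zR'+(a-5P-3Q)R+12zPQ,\\
 \mathcal TE&=-(2z+x^{-1})E'-2QE+4axz^2+mP(B-xC).
\end{align*}
The source terms are nonnegative for $x\ge0$. In the second equation, this uses that $C$ is nonincreasing there, so that $B\ge xC$. At time $L$ we have $z=\tanh x$, hence $R=0$ and $E\ge0$. Both functions vanish at $x=0$ and are continuous across atoms. Lemma~\ref{lem:comp}, applied on successive intervals, completes the proof.
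\end{proof}

We now normalize as in \cite{L2}. Let $\lambda=P(0)^{1/2}>0$. In \emph{normalized units}, the spatial variable is $\lambda x$, which we again call $x$; the function $z$ is divided by $\lambda$, and $P,a,Q,H$ are divided by $\lambda^2$. Then $z'=P=Q+a$, \eqref{eq:rel}, and \eqref{eq:backward} still hold, and $P(0)=1$. In these units we put
\[
 A=\frac C{C(0)},\qquad w=\int_0^xQ,\qquad j=Q(0),\qquad \mu=1-j.
\]
Thus $A'=-2zA$, $a=\mu A$, and $0\le j<1$.

\begin{corollary}\label{cor:profile}
In normalized units, $z$ is increasing and $H$ is nondecreasing on $[0,\infty)$, and there
\begin{gather}
 Q\ge jA,\qquad z^2\ge1-A,\qquad P+z^2\ge1,\qquad w\ge jz,\qquad zw-Q\ge\tfrac j2z^2-j,\label{eq:profile-a}\\
 \tanh x\le z\le x,\qquad \e^{-x^2}\le A\le\sech^2x.\label{eq:profile-b}
\end{gather}
\end{corollary}

\begin{proof}
The monotonicity claims follow from $P\ge a>0$ and \eqref{eq:rel}. By \eqref{eq:backward}, $Q/A$ is nondecreasing. Hence $Q\ge jA$, $P\ge A$, and $Q\ge jP$. Integrating the last inequality gives $w\ge jz$. Next, $(z^2)'\ge2zA=-A'$ gives $z^2\ge1-A$. Therefore $z'\ge1-z^2$ and $z\ge\tanh x$. Since $z/x$ is nonincreasing, $z\le x$, and the bounds on $A$ follow by integration. Finally, $(zw-Q)'\ge Pw\ge jzz'$.
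\end{proof}

\section{Forward inequalities}\label{s:forward}

In this section we use the original units and put $\tau(x)=\frac ht\tanh\frac{hx}t$.

\begin{proposition}\label{prop:forward}
The density of $|X_t|$ on $[0,\infty)$ is $\e^{mu(t,x)-V(x)}$, where $V$ is smooth and even, and $V'-x/t$ and $V''$ are bounded. Write $V'=x/t-\tau+v$. Then
\begin{enumerate}
\item[(i)] $V''\ge1/t-h^2/t^2$;
\item[(ii)] $v(x)/x$ is nonnegative and nonincreasing on $(0,\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: A formula for the density.}
Let $\mathsf b$ be a Brownian bridge from $0$ to $0$ on $[0,t]$, and define
\begin{equation}\label{eq:bridge}
 \e^{-V_\pm(x)}=g_t(x\mp h)\,\E\exp\Bigl(-\int_{[0,t)}u\bigl(s,\pm(1-\tfrac st)h+\tfrac stx+\mathsf b_s\bigr)\,\nu(\mathrm ds)\Bigr).
\end{equation}
Suppose first that $\nu$ is finitely supported. On an interval where $\zeta=m$, the function $\e^{mu}$ solves the backward heat equation, and $X$ is the corresponding Doob transform of Brownian motion. Multiplying the transition densities shows that $X_t$ has density $\e^{mu-V_+}$. As $t$ increases, $\e^{-V_\pm}$ solves the heat equation between atoms, and an atom of mass $c$ adds $cu$ to $V_\pm$. Since $V_-(x)=V_+(-x)$, we take $\e^{-V}=\e^{-V_+}+\e^{-V_-}$.

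The exponent in \eqref{eq:bridge} is nonpositive, and its $x$-derivatives of positive order have deterministic bounds. Hence $V_\pm'-x/t$ and all its derivatives are bounded, uniformly for $t$ away from zero. Along the approximations of Proposition~\ref{prop:known}(ii), dominated convergence shows that $V_\pm$ and their derivatives converge pointwise. The density formula therefore holds for every $\nu$, and it suffices to prove (i) and (ii) for finitely supported $\nu$.

\emph{Step 2: The lower bounds.}
Since $u$ is convex in $x$, Pr\'ekopa's theorem \cite{Prekopa} shows that the expectation in \eqref{eq:bridge} is log-concave. Thus $V_\pm''\ge1/t$. The difference $D=V_-'-V_+'$ equals $2h/t$ before the first positive atom and does not jump at atoms. Between atoms,
\[
 D_t=\tfrac12D''-V_+'D'-V_-''D.
\]
Because $V_-''\ge1/t$, the function $2h/t$ is a supersolution of this equation. Lemma~\ref{lem:comp}, applied to $2h/t\pm D$, gives $|D|\le2h/t$. With $\pi_\pm=\e^{V-V_\pm}$, which sum to one, we find
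\[
 V''=\pi_+V_+''+\pi_-V_-''-\pi_+\pi_-D^2\ge\frac1t-\frac{h^2}{t^2}.
\]
This proves (i). Similarly, for $x\ge0$,
\[
 V'(x)=\frac{V_+'(x)-V_+'(-x)}2-\frac{D(x)}2\tanh\Bigl(\frac12\int_0^xD\Bigr)\ge\frac xt-\tau(x),
\]
so $v\ge0$.

\emph{Step 3: Monotonicity of $v/x$.}
Let $b=\tau-x/t$, the logarithmic derivative of the heat solution $g_t(x-h)+g_t(x+h)$. Between atoms, $v_t=\frac12v''+(b-v)v'+b'v$. Hence $E=v-xv'$ satisfies
\[
 E_t=\frac12E''+\Bigl(b-v-\frac1x\Bigr)E'+\Bigl(2b'-\frac bx-v'\Bigr)E
 +\Bigl(\frac\tau x-\tau'-x\tau''\Bigr)v
\]
for $x>0$. The last term is nonnegative because $\tau$ is concave on $[0,\infty)$ and $\tau(0)=0$. The function $E$ vanishes at $x=0$, and it vanishes identically before the first positive atom. An atom of mass $c$ increases it by $c(B-xC)\ge0$. Lemma~\ref{lem:comp} gives $E\ge0$, which proves (ii).
\end{proof}

\section{The size of the field}\label{s:field}

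We return to normalized units and define
\[
 T=\lambda^2t,\qquad d=\frac1T,\qquad \kappa=\frac h{\lambda t},\qquad \theta=\kappa^2,\qquad
 \delta=(\theta-d)_+,\qquad \gamma=(d-\theta)_+.
\]
With $\tau=\kappa\tanh(\kappa x)$, Proposition~\ref{prop:forward} becomes
\begin{equation}\label{eq:forward}
 V''\ge d-\theta,\qquad V'=d\cdot x-\tau+v,\qquad v/x\ \text{nonnegative and nonincreasing on }(0,\infty).
\end{equation}

\begin{proposition}\label{prop:field}
If $\Gamma(t)\le tS(t)$, then
\begin{equation}\label{eq:field}
 \delta\le\frac1{12},\qquad \delta\le\frac\kappa4,\qquad \theta^2\le\gamma^2+\frac\gamma4+\frac4{25}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Gaussian comparison.}
In the original units, $B^2-tC^2$ at time $t$ is even and nondecreasing in $|x|$. So is the solution $G(s,x)$ of the backward heat equation with this terminal value. Since $BG'\ge0$, It\^o's formula gives $\Gamma(t)-tS(t)\ge G(0,h)$.

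Now let $I(x)=\int_0^xA$. For $\eta\ge0$, let $Y$ be Gaussian with mean $\sqrt{\eta T}$ and variance $T$, and set
\[
 \mathcal E(\eta)=\E\bigl[TA(Y)^2-I(Y)^2\bigr].
\]
This function is nonincreasing, and we have shown that $\mathcal E(\eta_0)\ge0$ for $\eta_0=h^2/t$. Thus $\mathcal E(\eta)<0$ implies $\eta_0<\eta$. In the rest of the proof, $\theta=\eta/T$ and $\kappa,\delta,\gamma$ are regarded as functions of $\eta$, and we must verify \eqref{eq:field} at $\eta_0$. For $\eta\le1$, we have $\delta=0$, and \eqref{eq:field} is equivalent to
\begin{equation}\label{eq:allowed}
 2\eta-1\le\tfrac14(1-\eta)T+\tfrac4{25}T^2.
\end{equation}
This condition is preserved when $\eta$ decreases or $T$ increases.

\emph{Step 2: The range $T\le3/8$.}
Gaussian integration by parts and the Cauchy--Schwarz inequality give $\Var I(Y)\ge T(\E A(Y))^2$. Since $\E A(Y)$ decreases with the mean of $Y$, we also have $\E I(Y)\ge\sqrt{\eta T}\,\E A(Y)$. Using $A\le1$, we get
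\[
 \mathcal E(\eta)\le T\,\E A(Y)\bigl(1-(1+\eta)\E A(Y)\bigr).
\]
For $\eta=1/2$, \eqref{eq:profile-b} gives $\E A(Y)\ge\E\e^{-Y^2}\ge(7/4)^{-1/2}\e^{-3/28}>2/3$. Hence $\eta_0<1/2$, and \eqref{eq:allowed} holds.

\emph{Step 3: An explicit bound.}
Comparing a square with a quarter disc gives $I^2\ge(\int_0^x\e^{-s^2}\dd s)^2\ge\frac\pi4(1-\e^{-x^2})$. Also,
\[
 \E A(Y)^2\le\frac{\e^{-\eta/2}}{\sqrt{2\pi T}}\int_\R\sech^4(x)\,\e^{-x^2/(2T)}\cosh(\kappa x)\dd x.
\]
If $\eta\le1$, then $\e^{-x^2/(2T)}\cosh(\kappa x)\le1$. If $\eta>1$ and $\theta\le1$, then
\[
 \e^{-x^2/(2T)}\cosh(\kappa x)\le\cosh(\kappa x)^{\delta/\theta}\le1+\tfrac\delta\theta(\cosh\kappa x-1)\le1+\delta(\cosh x-1).
\]
We have $\int\sech^4=4/3$, $\int\sech^3=\pi/2$, and $16/(3\pi\sqrt{2\pi})<0.678$. Hence, in both cases, $\frac4\pi\mathcal E(\eta)\le\mathcal G(T,\eta)-1$, where
\[
 \mathcal G(T,\eta)=\e^{-\eta/2}\Bigl(0.678\bigl(1+\tfrac\delta5\bigr)\sqrt T+\xi\e^{\eta\xi^2/2}\Bigr),
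 \qquad \xi=(1+2T)^{-1/2}.
\]

\emph{Step 4: The range $3/8\le T\le5/2$.}
For $\eta\le1$, the function $\mathcal G$ is decreasing in $\eta$. It is convex in $\sqrt T$ for $T\ge1/4$, because $\xi$ is, and $\xi\e^{\eta\xi^2/2}$ is increasing and convex in $\xi$. Direct evaluation gives
\[
\begin{array}{c|cccccc}
 i&0&1&2&3&4&5\\\hline
 T_i&0.375&0.9&1.3&1.7&2.1&2.5\\
 \eta_i&0.53&0.53&0.60&0.68&0.77&0.85\\
 \text{upper bound for }\mathcal G(T_i,\eta_i)&0.994&0.998&0.998&0.996&0.990&0.988
\end{array}
\]
For $T\in[T_{i-1},T_i]$, it follows that $\mathcal G(T,\eta_i)<1$, so $\eta_0<\eta_i$. Each pair $(T_{i-1},\eta_i)$ satisfies \eqref{eq:allowed}: the left sides are $0.06$, $0.2$, $0.36$, $0.54$, $0.7$, and the right sides exceed $0.066$, $0.21$, $0.37$, $0.56$, $0.78$. Thus \eqref{eq:allowed} holds at $(T,\eta_0)$.

\emph{Step 5: The range $T\ge5/2$.}
Take $\eta=\log(T/2+6/5)$. Then $\eta\le2T/5$, so $\theta\le2/5$. The tangent line bound $\e^s\ge6(1+s-\log6)$ gives $\e^{1+T/12}\ge T/2+12-6\log6>\e^\eta$, so $\delta\le1/12$. Moreover,
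\[
 \xi\e^{\eta\xi^2/2}=(2T)^{-1/2}(1-\xi^2)^{1/2}\e^{\eta\xi^2/2}\le(2T)^{-1/2}\e^{\delta/4}.
\]
Therefore $\e^\eta\mathcal G^2\le(0.69\sqrt T+0.73/\sqrt T)^2<T/2+6/5$, and $\eta_0<\eta$. This proves the first and third inequalities in \eqref{eq:field}.

If the second failed at $\eta_0$, then $\kappa/4<\delta\le\min\{\kappa^2,1/12\}$, so $1/4<\kappa<1/3$. It would follow that $1/\eta_0=1-\delta/\theta<1/4$ and $T=\eta_0/\theta<16\eta_0$. Then $\e^{\eta_0}<8\eta_0+6/5$, which is false for $\eta_0>4$.
\end{proof}

We also need an elementary inequality.

\begin{lemma}\label{lem:tau}
For all $\kappa\ge0$ and $x>0$, we have $\tau\tau'\coth x+\frac13\tau^2<\theta^2+\frac1{25}$.
\end{lemma}

\begin{proof}
Put $p=\tanh^2(\kappa x)$, so that $\tau^2=\theta p$ and $\tau'=\theta(1-p)$. If $\theta\ge1$, then $\tau\coth x\le\theta$, and the left side is at most $\theta^2$. If $\theta<1$, then $\kappa\sinh x\ge\sinh(\kappa x)$, which gives
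\[
 \tau\coth x\le\kappa\sqrt{\theta+(1-\theta)p}\le\theta+\tfrac12(1-\theta)p.
\]
The left side is then at most $\theta^2+\theta\bigl(\frac{5-9\theta}6p-\frac{1-\theta}2p^2\bigr)$. The second summand is nonpositive if $\theta\ge5/9$. Otherwise it is at most
\[
 \frac{\theta(5-9\theta)^2}{72(1-\theta)}\le\frac{22\theta\,(10-18\theta)(5-4\theta)}{44\cdot72}\le\frac{125}{3168}<\frac1{25},
\]
by the inequality of arithmetic and geometric means.
\end{proof}

\section{The crossing property}\label{s:crossing}

\begin{proposition}\label{prop:crossing}
Let $h\ge0$, let $\nu$ be a probability measure on $[0,L]$, and let $t\in(0,L)$ satisfy $\nu([0,t))>0$. If $\Gamma\le tS$ and $S_1\ge0$ at time $t$, then
\[
 SS_2>\tfrac32S_1^2\qquad\text{and}\qquad j\ge\tfrac3{11}.
\]
\end{proposition}

Throughout this section, we assume these hypotheses and work on $[0,\infty)$ in normalized units. Let $\rho$ be the probability density proportional to $C^2\e^{mu-V}$, and set
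\[
 y=z^2,\qquad \Phi=2y-a,\qquad f=\E_\rho\Phi,\qquad N=V'+w.
\]
Then $-\rho'/\rho=N+3z$. The function $\Phi$ is strictly increasing, since $\Phi'=2z(2Q+3a)$. We let $x_0>0$ be the point where $\Phi(x_0)=f$. Substituting $C'=-2zC$ and $C''=(4y-2P)C$ in \eqref{eq:moments} gives $S_1=2\lambda^2Sf$, so $f\ge0$. It also gives
\begin{equation}\label{eq:D}
 \mathcal D:=\frac{SS_2-\frac32S_1^2}{2\lambda^4S^2}=\E_\rho\bigl[2(2y-P)^2-24ay+3a^2\bigr]-3f^2.
\end{equation}
The density $\rho$ has Gaussian tails, and all integrands below grow at most polynomially. Hence $\E_\rho g'=\E_\rho[g(N+3z)]$ whenever $g(0)=0$. In particular,
\begin{equation}\label{eq:ibp}
 \E_\rho[zg']=\E_\rho[g\Theta]\quad\text{for even }g,\qquad \Theta=zN+3y-P,
\end{equation}
and $\E_\rho\Theta=0$. Finally, put
\[
 Z=\Theta-\tfrac43(\Phi-f),\qquad K=y+a+\tfrac23H.
\]
The first lemma rearranges the identity in the proof of \cite[Proposition~5.1]{L1}. We give a derivation at a fixed time.

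\begin{lemma}\label{lem:identity}
We have
\begin{equation}\label{eq:identity}
 \mathcal D=f\,\E_\rho[zN+y]+\E_\rho[HZ]+\tfrac12\Cov_\rho(\Phi,N^2-V''+K).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:ibp} and $N'=V''+Q$, the right side equals
\[
 f\,\E_\rho[P-2y]+\E_\rho[zH']+\tfrac12\Cov_\rho(\Phi,N^2-N')+\E_\rho\bigl[(\Phi-f)(\tfrac52P-\tfrac12y-3a)\bigr].
\]
Let $\Xi=4P+5a-6y+3f$, so that $z\Xi=\Phi'-3z(\Phi-f)$. Integrating by parts with $g=(\Phi-f)N$, and then using \eqref{eq:ibp}, we find
\[
 \Cov_\rho(\Phi,N^2-N')=\E_\rho[zN\Xi]=\E_\rho[z\Xi'+(P-3y)\Xi].
\]
Next, $\frac12z\Xi'+zH'=-4yP-11ay$. The terms that contain $f$ add up to $f\,\E_\rho[3a-6y]=-3f^2$. The others add up to the expectation of
\[
 -4yP-11ay+\tfrac12(P-3y)(4P+5a-6y)+(2y-a)(\tfrac52P-\tfrac12y-3a),
\]
and this polynomial equals $2(2y-P)^2-24ay+3a^2$.
\end{proof}

The second lemma turns the hypothesis $f\ge0$ into a lower bound on $Q$.

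\begin{lemma}\label{lem:Q}
We have $j\ge3/11$, $N\ge0$, and $Q\ge\frac15A/A(x_0)$. In particular, $Q\ge1/5$ on $[0,x_0]$.
\end{lemma}

\begin{proof}
By \eqref{eq:forward} and \eqref{eq:field}, $V'\ge-x/12$. We claim that also $V'\ge-z/4$. This is clear if $\delta=0$. If $\delta>0$, then $\theta\le2/5$ by \eqref{eq:field}, and $x\ge\tau/\theta$ gives
\[
 V'\ge-\frac\delta\theta\tau=-\frac\delta\kappa\tanh(\kappa x)\ge-\frac z4.
\]
Consequently $1=\E_\rho[x(N+3z)]\ge\frac{11}4\E_\rho[xz]$, and $\E_\rho[zV']\ge-1/33$.

By \eqref{eq:profile-a}, $\Theta\ge zV'+(1+\frac j2)y+\Phi-j$. Taking expectations gives
\[
 j+\tfrac1{33}\ge(1+\tfrac j2)\E_\rho y+f.
\]
Put $\omega=(f+\mu)/(2+\mu)$. Since $A\ge1-y$, we have $f\le2\E_\rho y-\mu(1-\E_\rho y)$, that is, $\E_\rho y\ge\omega$. We insert this bound and the identity $f=(3-j)\omega-(1-j)$ into the previous display. Together with $f\ge0$, this yields
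\[
 \frac{1-j}{3-j}\le\omega\le\frac{68}{33(8-j)}.
\]
Comparing the outer terms gives $(11j-3)(3j-20)\le0$, so $j\ge3/11$. Hence $N\ge(j-\frac14)z\ge0$.

Finally, $f=\Phi(x_0)\ge2-(2+\mu)A(x_0)$, which means that $A(x_0)\ge1-\omega$. Therefore
\[
 jA(x_0)\ge j\Bigl(1-\frac{68}{33(8-j)}\Bigr)\ge\frac15,
\]
because the middle expression increases on $[3/11,1]$ and equals $1/5$ at $3/11$. The inequality $Q\ge jA$ completes the proof.
\end{proof}

Since $f,N\ge0$, the first term in \eqref{eq:identity} is nonnegative. To treat the others, let
\[
 \ell=-\log A,\qquad \varepsilon=\gamma^2+\gamma/4,\qquad \widetilde K=K+\varepsilon\ell-\tau^2.
\]
Note that $\ell'=2z$. Since $V''=d-\theta+\tau^2+v'$, we have
\begin{equation}\label{eq:split}
 N^2-V''+K=(\theta-d)-v'+(N^2-\varepsilon\ell)+\widetilde K.
\end{equation}

\begin{lemma}\label{lem:easy}
We have $\E_\rho[HZ]\ge0$ and $\Cov_\rho(\Phi,-v')\ge0$.
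\end{lemma}

\begin{proof}
Write $Z=zN+\frac13(P+y)-\frac43(Q-f)$. At any point where $Z\le0$, \eqref{eq:profile-a} gives $Q\ge1/4$. If this point is positive, then \eqref{eq:rel} and \eqref{eq:backward} give
\[
 Z'=PN+z(V''+Q)+\tfrac23zQ-Q'\ge z\bigl(\tfrac23Q-\delta\bigr)>0.
\]
Since $\E_\rho Z=0$, there is an $x_1$ such that $Z\le0$ on $[0,x_1]$ and $Z\ge0$ on $[x_1,\infty)$. As $H$ is nondecreasing, $\E_\rho[HZ]=\E_\rho[(H-H(x_1))Z]\ge0$.

For the second claim, let $\Omega(x)=\int_0^x(f-\Phi)\rho$. This function is nonnegative and vanishes at $0$ and at infinity. Since $\rho$ is decreasing, $\Omega$ is concave on $[0,x_0]$, and it is decreasing afterward. Hence $x\Omega'\le\Omega$ everywhere. With $k=v/x$, which is nonincreasing,
\[
 \Cov_\rho(\Phi,-v')=\int_0^\infty\Omega'\,(k+xk')\dd x=\int_0^\infty(x\Omega'-\Omega)\,k'\dd x\ge0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:N}
We have $\Cov_\rho(\Phi,N^2-\varepsilon\ell)\ge0$.
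\end{lemma}

\begin{proof}
If $d\ge\theta$, then $N'\ge\gamma$ and $N\ge\gamma x+jz\ge(\gamma+\frac14)z$. Thus $N^2-\varepsilon\ell$ is nondecreasing, and the claim follows.

Suppose that $d<\theta$, so that $\varepsilon=0$. Write $N_0=N(x_0)\ge0$. The covariance equals $\E_\rho[(\Phi-f)(N^2-N_0^2)]$. On $[0,x_0]$, the integrand is nonnegative, because $N\ge0$ and $N'\ge Q-\frac1{12}>0$. On $(x_0,\infty)$, we use $N^2-N_0^2\ge2N_0(N-N_0)$. It remains to show that
\begin{equation}\label{eq:tail}
 \int_{x_0}^\infty(N-N_0)(\Phi-f)\rho\dd x\ge0.
\end{equation}

We use the following rule twice. If $g\ge0$ before $s_*$ and $g\le0$ after $s_*$, and $k$ is nonincreasing, then $gk\ge k(s_*)g$. Change variables to $s=\ell(x)-\ell(x_0)\in(0,\infty)$. By Lemma~\ref{lem:Q},
\[
 \frac{\mathrm dN}{\mathrm ds}\ge\frac1{2z}\Bigl(\frac{\e^{-s}}5-\frac1{12}\Bigr).
\]
Since $1/z$ is decreasing, the rule gives a constant $c>0$ such that
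\[
 N-N_0\ge c\,g(s),\qquad g(s)=\frac{1-\e^{-s}}5-\frac s{12}.
\]
The concave function $g$ changes sign once, from positive to negative. Next,
\[
 (\Phi-f)\rho\dd x=\frac{\Phi-f}{\e^{s/2}-1}\cdot\frac{\e^{3s/2}\rho}{2z}\cdot(\e^{-s}-\e^{-3s/2})\dd s.
\]
The derivative of $\Phi$ with respect to $\e^{s/2}$ is $2\e^{-s/2}(2Q+3a)$, which is nonincreasing because $Q'\le zQ$. Hence the first factor on the right is nonincreasing. So is the second, because $N\ge0$. By the rule, the integral in \eqref{eq:tail} is at least a positive multiple of
\[
 \int_0^\infty g(s)(\e^{-s}-\e^{-3s/2})\dd s=\frac15\cdot\frac7{30}-\frac1{12}\cdot\frac59=\frac1{2700}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:K}
We have $\Cov_\rho(\Phi,\widetilde K)>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:rel} and \eqref{eq:backward},
\[
 K'\ge2zQ,\qquad (K+3Q)'=\tfrac53(Q'+2zQ)\ge0.
\]
Lemma~\ref{lem:tau}, \eqref{eq:field}, and $z\ge\tanh x$ give $\tau\tau'/z<\varepsilon+\frac15-\frac13\tau^2$. Therefore
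\begin{equation}\label{eq:K}
 \widetilde K'>2z\bigl(Q-\tfrac15+\tfrac13\tau^2\bigr)\qquad\text{for }x>0.
\end{equation}
By Lemma~\ref{lem:Q}, $\widetilde K'>0$ on $(0,x_0]$.

Suppose that $x>x_0$ and $\widetilde K(x)\le\widetilde K(x_0)$. Then $K(x)-K(x_0)\le\tau(x)^2$. Since $K+3Q$ is nondecreasing, $Q(x)\ge\frac15-\frac13\tau(x)^2$, and \eqref{eq:K} gives $\widetilde K'(x)>0$. Hence $\widetilde K$ cannot return to the level $\widetilde K(x_0)$ after $x_0$. We conclude that $(\Phi-f)(\widetilde K-\widetilde K(x_0))>0$ for $x\ne x_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crossing}]
The bound on $j$ is part of Lemma~\ref{lem:Q}. Substituting \eqref{eq:split} into \eqref{eq:identity} and applying Lemmas~\ref{lem:easy}, \ref{lem:N}, and~\ref{lem:K} gives $\mathcal D>0$. By \eqref{eq:D}, this is the remaining claim.
\end{proof}

\section{Proof of the main results}\label{s:proof}

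Let $\nu=\nu_{L,h}$, and let $t_-$ and $t_+$ be the smallest and largest points of its support.

\begin{proposition}\label{prop:connected}
We have $\supp\nu=[t_-,t_+]$, and $t_-=0$ if and only if $h=0$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:opt} shows that $t_-=0$ implies $h=0$. Suppose that $h=0$ and $t_->0$. On $(0,t_-)$, the function $q$ is linear and $S'=\E(C')^2>0$. By \eqref{eq:opt},
\[
 \Gamma(t_-)<t_-S(t_-)\le t_-q'(t_-)=q(t_-),
\]
which is a contradiction.

Now suppose that $(t_1,t_2)$ is a component of $[t_-,t_+]\setminus\supp\nu$. On this interval $\zeta$ equals a constant $m>0$. Define $\psi=S^{-1/2}-\Delta/\sqrt\alpha$. On $(t_1,t_2)$,
\[
 \psi'=-\frac{S_1}{2S^{3/2}}+\frac m{\sqrt\alpha},\qquad
 \psi''=-\frac{SS_2-\frac32S_1^2}{2S^{5/2}}.
\]
In particular, $\psi'\le0$ implies $S_1>0$. Proposition~\ref{prop:crossing} therefore gives
\begin{equation}\label{eq:psi}
 \Gamma\le tS\ \text{ and }\ \psi'\le0\quad\Longrightarrow\quad\psi''<0.
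\end{equation}

By Lemma~\ref{lem:opt}, $q-\Gamma$ vanishes at $t_1$ and $t_2$ and has integral zero between them. Its maximum on $[t_1,t_2]$ is thus nonnegative and is attained at an interior point $t_*$. The derivative $q'-S$ is a smooth positive multiple of $\psi$, so $\psi(t_*)=0$ and $\psi'(t_*)\le0$. By \eqref{eq:q-convex}, we also have $\Gamma\le q\le tq'=tS$ at $t_*$. Hence $\psi''(t_*)<0$.

Let $[t_*,t_3)$ be the longest interval in $[t_*,t_2)$ on which $\psi''<0$. On it, $\psi'\le0$ and $(\Gamma-tS)'=-tS_1<0$. If $t_3<t_2$, then the hypotheses of \eqref{eq:psi} hold at $t_3$, so the interval can be extended. Thus $t_3=t_2$, and $\psi(t_2)<0$. This contradicts \eqref{eq:opt} at $t_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:connected}, it remains to treat the case $t_-<t_+$. On $[t_-,t_+]$ we have $\Gamma=q$, and therefore $S=\alpha/\Delta^2$. Differentiating gives, almost everywhere,
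\begin{equation}\label{eq:marginal}
 \E(C')^2-2\zeta\,\E C^3=2\alpha^{-1/2}\zeta S^{3/2}.
\end{equation}
Since $\zeta$ is right continuous and the moments are continuous,
\begin{equation}\label{eq:quotient}
 \zeta(t)=\frac{\E(C')^2}{2\E C^3+2\alpha^{-1/2}S^{3/2}}\qquad\text{for }t_-\le t<t_+.
\end{equation}
We bootstrap as in \cite{AC,L1}. If all moments belong to $C^k([t_-,t_+])$, then so does the right side of \eqref{eq:quotient}. By Proposition~\ref{prop:known}(iii), all moments then belong to $C^{k+1}([t_-,t_+])$. The quotient is therefore smooth on $[t_-,t_+]$, and \eqref{eq:form} holds with $\varrho$ equal to its derivative.

By continuity, \eqref{eq:marginal} gives $S_1=2\alpha^{-1/2}mS^{3/2}>0$ on $(t_-,t_+]$, where $m=\nu([0,t))$. There we also have $\Gamma=q\le tq'=tS$, so Proposition~\ref{prop:crossing} applies. Differentiating \eqref{eq:marginal} gives
\[
 \varrho=\frac{S_2-\frac32S_1^2/S}{2\E C^3+2\alpha^{-1/2}S^{3/2}}>0\qquad\text{on }(t_-,t_+).
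\]
At $t_+$ we have $C=\sech^2x$. Hence $\lambda=1$ and $j=1-\nu([0,t_+))=c_+$, so $c_+\ge3/11$.

Finally, $c_-$ is the value of \eqref{eq:quotient} at $t_-$. If $h=0$, then $t_-=0$ and $C'(0,0)=0$, so $c_-=0$. If $h>0$, then $X_{t_-}$ is a nondegenerate Gaussian variable. Since $C>0$ and $B$ is bounded, $C'(t_-,\cdot)$ is not identically zero, so $c_->0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phases}]
If $t_-<t_+$, then $S(t_+)=\alpha/\Delta(t_+)^2$, and \eqref{eq:stat} gives
\[
 \frac1\beta=\E\sech^2X_{t_+}+\bigl(\alpha\,\E\sech^4X_{t_+}\bigr)^{1/2}<1+\sqrt\alpha.
\]
This proves the first claim. For the rest, suppose that $\beta(1+\sqrt\alpha)>1$ and $\nu=\delta_t$. We derive a contradiction in each case.

(a) If $h=0$, then $t=0$. Here \eqref{eq:opt} reads $1\le\alpha/L^2$, so \eqref{eq:stat} gives $1/\beta=1+\alpha/L\ge1+\sqrt\alpha$. This is a contradiction. So far we have used only the first identity in \eqref{eq:stat}, so the statement for Gaussian patterns is proved as well.

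We may now assume that $h>0$, and hence that $t>0$. Let $Y$ be Gaussian with mean $h$ and variance $t$, and put
\[
 \eta=h^2/t,\qquad M=\E\tanh Y,\qquad q=\E\tanh^2Y.
\]
With $\Delta=L-t$, \eqref{eq:opt} and \eqref{eq:stat} become
\begin{equation}\label{eq:RS}
 q=\frac{\alpha t}{\Delta^2},\qquad t\,\E\sech^4Y\le q,\qquad \frac1\beta=1-q+\frac\alpha\Delta,\qquad h=\beta M.
\end{equation}

(b) Multiplying the third relation by $h$ gives
\[
 M=h(1-q)+\sqrt{\alpha q\eta}\ge h(1-q)+M\sqrt{\alpha\eta}.
\]
Let $c(s)=\E\sech^2(Y-h+s)$. The function $c(s)\e^{s^2/(2t)}=\int\sech^2(x)g_t(x)\cosh(sx/t)\dd x$ increases for $s\ge0$. Thus $M=\int_0^hc\le h(1-q)\e^{\eta/2}$. It follows that
\[
 \sqrt{\alpha\eta}\le1-\e^{-\eta/2}<\frac{\eta/2}{1+\eta/4}\le\frac{\sqrt\eta}2,
\]
so $\alpha<1/4$. This contradicts the assumption in (b).

(c) We have just shown that $\alpha<1/4$, so the assumption in (c) gives $\alpha\beta\ge\frac32\e^2>11$. The third relation in \eqref{eq:RS} implies $q\ge1-1/\beta$ and $\Delta\ge\alpha\beta$. Therefore
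\[
 t\ge q\alpha\beta^2>1,\qquad \eta\le\frac1{\alpha q}\le\frac1\alpha+\frac1{\alpha(\beta-1)}<\frac1\alpha+\frac1{10}.
\]
Moreover, $\E\sech^4Y\ge\E\e^{-2Y^2}\ge(5t)^{-1/2}\e^{-\eta/2}$. The second relation in \eqref{eq:RS} now yields
\[
 q\ge\sqrt{q/5}\;\beta\sqrt\alpha\,\e^{-\eta/2}\ge\frac{3\e^{-1/20}}{\sqrt5}\sqrt q>\sqrt q,
\]
which is impossible because $0<q<1$.
\end{proof}

\end{document}
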